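\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\br}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\backslash}
\newcommand{\sn}{\mathsf n}
\newcommand{\core}{\operatorname{core}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Closures of totally geodesic submanifolds]{Closures of totally geodesic submanifolds in variable negative curvature}
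\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of the theorems of Ratner and Shah for metrics of variable curvature. Let $\cM$ be a closed, or more generally geometrically finite, negatively curved manifold whose metric is smooth and strictly quarter-pinched, with bounded derivatives of curvature. We show that the closure of every totally geodesic submanifold of dimension at least two in the convex core is a totally geodesic submanifold of finite volume. This closure has constant curvature unless the submanifold was already closed. If $\cM$ is not a hyperbolic manifold of finite volume, it follows that the core contains only finitely many maximal totally geodesic submanifolds, all properly immersed. The codimension is arbitrary and no analyticity is assumed. In particular, the conjecture of Filip, Fisher and Lowe holds for these metrics.
\end{abstract}

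\maketitle
\tableofcontents

\section{Introduction}

The closure of a geodesic in a closed hyperbolic manifold can be very irregular. By the theorems of Ratner \cite{Ra} and Shah \cite{Sh}, nothing of the kind happens in higher dimension: the closure of a complete totally geodesic submanifold of dimension at least two is again a totally geodesic submanifold. Lee and Oh \cite{LO} proved the same statement inside the convex core of a geometrically finite rank-one locally symmetric manifold, and derived properness and finiteness theorems in infinite volume.

All of these results come from unipotent flows on a homogeneous space. When the curvature varies there is no such flow, and it is natural to ask whether the rigidity belongs to negative curvature or only to symmetry. The purpose of this paper is to show that it survives in variable curvature, in every codimension, under strict quarter-pinching. In fact, totally geodesic submanifolds can accumulate only inside a totally geodesic submanifold of constant curvature.

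\medskip

Let $\cM=\Gamma\ba X$ be a complete connected $C^\infty$ Riemannian manifold with universal cover $X$. We assume that its sectional curvature satisfies
\begin{equation}\label{pinch}
-b^2\le K\le -a^2,\qquad 0<a\le b<2a,
\end{equation}
and that every covariant derivative of the curvature tensor is bounded, which is automatic if $\cM$ is compact. Let $\Lambda\subset\partial_\infty X$ be the limit set of $\Gamma$, and let $\core(\cM)=\Gamma\ba\hull(\Lambda)$ be the convex core. We assume throughout that
$$\text{$\cM$ is geometrically finite}$$
in the sense of Bowditch \cite{Bow}, with $\Gamma$ non-elementary. This includes closed manifolds and manifolds of finite volume, for which $\core(\cM)=\cM$.

\subsection*{Closures of totally geodesic submanifolds}
A \emph{totally geodesic subspace} of $X$ is a complete connected totally geodesic submanifold $Y$ of \textbf{dimension at least two}. Its image $\cN$ in $\cM$ is a \emph{totally geodesic submanifold}. The volume of $\cN$ is that of $\Gamma_Y\ba Y$, where $\Gamma_Y$ is the stabilizer of $Y$. If this volume is finite, then $\cN$ is properly immersed and lies in $\core(\cM)$ (Lemma \ref{finvol}).

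\begin{theorem}[Rigidity]\label{rigid}
Let $\cN$ be a totally geodesic submanifold contained in $\core(\cM)$. Then $\overline{\cN}$ is a totally geodesic submanifold of finite volume. If $\overline\cN\ne\cN$, then $\overline\cN$ has constant sectional curvature.
\end{theorem}

For example, a single dense totally geodesic surface forces a closed manifold satisfying \eqref{pinch} to have constant curvature.

\subsection*{Properness and finiteness}
The next theorem describes all totally geodesic submanifolds of the core at once.

\begin{theorem}[Finiteness]\label{structure}
There are finitely many totally geodesic submanifolds $\cN_1,\dots,\cN_r$ of finite volume such that every totally geodesic submanifold of $\core(\cM)$ is either equal to some $\cN_j$, or contained in some $\cN_j$ of constant curvature.
\end{theorem}

Call a totally geodesic submanifold of $\core(\cM)$ \emph{maximal} if it is maximal among those of dimension less than $\dim\cM$.

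\begin{cor}[Properness]\label{proper}
Suppose that $\cM$ has infinite volume or non-constant curvature. Then $\core(\cM)$ contains only finitely many maximal totally geodesic submanifolds, and each of them is properly immersed and has finite volume.
\end{cor}

This applies, for instance, to every metric satisfying \eqref{pinch} on the manifolds of Gromov and Thurston \cite{GT}, which carry no metric of constant curvature.

\begin{rmk}
In constant curvature and infinite volume, Corollary \ref{proper} is due to Lee and Oh \cite{LO}, following McMullen--Mohammadi--Oh \cite{MMO} and Benoist--Oh \cite{BO} in dimension three. The proof given here does not use Ratner's classification of invariant measures.
\end{rmk}

\subsection*{Constant curvature and arithmeticity}
Bader, Fisher, Miller and Stover \cite{BFMS} proved that a real hyperbolic manifold of finite volume is arithmetic if infinitely many of its proper totally geodesic submanifolds of finite volume are maximal among such submanifolds. See also Margulis--Mohammadi \cite{MM} in dimension three, and Miller \cite{Mi} for manifolds with Fuchsian ends. Together with Theorem \ref{structure}, this gives:

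\begin{theorem}\label{arith}
Suppose that infinitely many totally geodesic submanifolds of $\cM$ are maximal among the proper ones of finite volume. Then, up to scaling, $\cM$ is an arithmetic real hyperbolic manifold of finite volume.
\end{theorem}

\begin{rmk}
The closest earlier work is that of Filip, Fisher and Lowe \cite{FFL}. They proved that a closed \emph{real-analytic} negatively curved manifold with infinitely many closed totally geodesic \emph{hypersurfaces} has constant curvature. In most dimensions they reached the same conclusion from one non-closed hypersurface. They asked whether analyticity can be removed, and conjectured that infinitely many maximal closed totally geodesic submanifolds, of any codimension, force local symmetry. Theorem \ref{arith} settles both points for metrics satisfying \eqref{pinch}. Related results were obtained by Zeghib \cite{Ze} for embedded hypersurfaces, by Lowe \cite{Lo} under assumptions on the topology and curvature, and by Hanson \cite{Ha} for products.
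\end{rmk}

\begin{rmk}
The constant in \eqref{pinch} is optimal for Theorems \ref{rigid}, \ref{structure} and \ref{arith}, since complex hyperbolic manifolds have $b=2a$. We prove nothing about metrics with $b\ge 2a$. In particular, our results contain neither the unpinched theorem of \cite{FFL} nor the cases of \cite{LO} that are not real hyperbolic.
\end{rmk}

\subsection*{On the proof}
Suppose that $k$-dimensional totally geodesic submanifolds accumulate. Averaging them along the geodesic flow produces a measure $m$, whose support gives a closed set $Z$ of tangent $k$-planes. An avoidance theorem shows that $m$ does not charge any submanifold of finite volume that fails to contain the given ones. It plays the role of the theorem of Dani and Margulis \cite{DM}, and its proof is a logarithmic form of the contraction argument of Eskin, Margulis and Mozes \cite{EMM}.

In \cite{FFL}, analyticity makes the set of totally geodesic planes an analytic set. Here $Z$ could a priori be transversally a Cantor set. It nevertheless has a Zariski tangent space, defined by the smooth functions vanishing on it, and this space consists of Jacobi fields along the leaves. The pinching makes the boundary values of these fields differentiable, which forces many of them to vanish along geodesics. Their Wronskians are Killing fields, and there are enough of these to make the leaves hyperbolic. A bracket computation then shows that the ambient curvature is constant in one more direction (Theorem \ref{linear}).

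At this point a unipotent group does act, though only on the frames tangent to $Z$. We adapt the polynomial drift of Margulis \cite{Ma} and Ratner to this action. The strict inequality in \eqref{pinch} makes the nonlinear errors summable. The drift produces a totally geodesic hyperbolic half-space of dimension $k+1$ (Theorem \ref{key}), and the main results follow by induction on $k$.

\subsection*{Organization}
\begin{itemize}
\item Section \ref{sec.jacobi} collects the facts we need about Jacobi fields.
\item Section \ref{sec.gibbs} constructs the measure $m$ and proves the avoidance theorem.
\item Sections \ref{sec.tangent} and \ref{sec.linear} determine the infinitesimal structure of $Z$.
\item Section \ref{sec.drift} contains the drift argument.
\item Section \ref{sec.proofs} proves the theorems stated above.
\end{itemize}

\section{Jacobi fields along totally geodesic subspaces}\label{sec.jacobi}
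In this section we fix notation and describe the infinitesimal deformations of a totally geodesic subspace. We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$. The curvature tensor $R$ is normalized so that the Jacobi equation is $J''+R(J,\dot c)\dot c=0$. Objects on $\cM$ are identified with $\Gamma$-invariant objects on $X$.

\subsection*{Geodesics and horospheres}
A normal Jacobi field along a geodesic $c$ is \emph{stable} if it is bounded for $t\ge0$, and \emph{unstable} if it is bounded for $t\le 0$. A stable field is determined by $J(0)$, which is arbitrary, and
\begin{equation}\label{rauch}
e^{-bt}|J(0)|\le|J(t)|\le e^{-at}|J(0)|\qquad(t\ge0).
\end{equation}
Every normal Jacobi field is the sum of a stable and an unstable field, both of size $O(|J(0)|+|J'(0)|)$ at time $0$. Since $b<2a$,
\begin{equation}\label{gap}
\text{a Jacobi field which is $O(e^{-2a|t|})$ at either end of $c$ vanishes.}
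\end{equation}

Let $L$ be a totally geodesic subspace and $g_t$ the geodesic flow. The \emph{horosphere} $W(v)$ of $v\in T^1L$ is its strong unstable manifold in $T^1L$. The forward endpoint identifies $W(v)$ with $\partial_\infty L$ minus a point. By absolute continuity \cite[Appendix]{Ba}, the resulting measure class on $\partial_\infty L$ is independent of $v$.

The following lemma is a case of non-stationary linearization \cite{GK}.

\begin{lemma}\label{lin}
Let $c$ be a geodesic of $L$. For every unstable Jacobi field $J$ of $L$ along $c$ there is a unique geodesic $c_J$ of $L$ with
$$d\big(c_J(t),\exp J(t)\big)=O(e^{-2a|t|})\quad\text{as }t\to-\infty.$$
The map $J\mapsto\dot c_J(0)$ is a $C^1$ diffeomorphism onto $W(\dot c(0))$. The analogous statement holds for stable fields.
\end{lemma}
\begin{proof}
Let $h_n$ be the exponential chart of $W(\dot c(-n))$ at $\dot c(-n)$, and put $F_n=Dg_n\circ h_n^{-1}\circ g_{-n}$. The maps $Dg_1\circ h_{n+1}^{-1}\circ g_{-1}$ and $h_n^{-1}$ are uniformly $C^2$ and agree to first order at $\dot c(-n)$. Hence $\|F_{n+1}-F_n\|_{C^1}\lesssim e^{(b-2a)n}$ on compact subsets of $W(\dot c(0))$. The limit $F$ is $C^1$, differs from $h_0^{-1}$ by a quadratic error, and is a diffeomorphism on a ball of uniform radius. The flow conjugates $F$ to the corresponding map at $\dot c(t)$. So $F$ is a global diffeomorphism, and $F^{-1}$ has the stated property. Uniqueness holds because distinct geodesics cannot approach each other faster than $e^{-b|t|}$.
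\end{proof}

\subsection*{Jacobi fields along a subspace}
A \emph{Jacobi field along $L$} is a normal vector field $\xi$ whose restriction to every geodesic of $L$ is a Jacobi field. Such fields arise as follows. Suppose that totally geodesic submanifolds converge to $L$, and write them locally as graphs of normal fields. After rescaling to have a unit $1$-jet at one point, these fields subconverge, in $C^1$ on compact sets, to a Jacobi field along $L$. This is the linearization of the geodesic equation.

By polarization and the Bianchi identity, a Jacobi field along $L$ satisfies
\begin{equation}\label{second}
\nabla^2_{u,w}\xi=R(u,\xi)w\qquad(u,w\in TL).
\end{equation}
So $\xi$ is determined by its $1$-jet at any point. The norms $\|\xi\|_x=|\xi(x)|+|\nabla\xi(x)|$ at points a bounded distance apart are comparable. At a zero of $\xi$, differentiating \eqref{second} and using the Ricci identity gives
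\begin{equation}\label{ricci}
R(u,\nabla_p\xi)w-R(p,\nabla_u\xi)w=R(p,u)\nabla_w\xi-\nabla_{R(p,u)w}\xi .
\end{equation}

We say that $\xi$ is \emph{bounded at} $\zeta\in\partial_\infty L$ if $|\xi|$ is bounded along one, and hence every, ray $c$ to $\zeta$. It \emph{decays at} $\zeta$ if $\|\xi\|_{c(t)}\to0$. In that case \eqref{rauch} and \eqref{second} give $\|\xi\|_{c(t)}\lesssim e^{-at}\|\xi\|_{c(0)}$.

\begin{lemma}\label{basic}
Let $\xi,\eta$ be Jacobi fields along $L$.
\begin{enumerate}
\item If $\xi$ vanishes along a geodesic $c$, then $\nabla\xi$ is parallel along $c$ and
$$R(\nabla_p\xi,\dot c)\dot c=\nabla_{R(p,\dot c)\dot c}\,\xi .$$
Hence $\nabla_J\xi$ is a Jacobi field for every Jacobi field $J$ of $L$ along $c$.
\item The formula $\langle \mathsf K(\xi,\eta),u\rangle=\langle\nabla_u\xi,\eta\rangle-\langle\xi,\nabla_u\eta\rangle$ defines a Killing field $\mathsf K(\xi,\eta)$ on $L$.
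\item If $\xi$ is bounded at two distinct points, it vanishes along the geodesic joining them. If it also decays at one of them, then $\xi=0$.
\item If $\xi\ne0$, then $\xi$ is bounded only at a null set of boundary points.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{second} and from \eqref{ricci} with $u=w=\dot c$. In (2), the right side is a Wronskian, hence constant along geodesics, and this characterizes Killing fields. Part (3) follows from \eqref{rauch} and (1). For (4), a geodesic containing two zeros of $\xi$ consists of zeros, so the zero set is a proper totally geodesic subset. By (3), the points in question number at most one or lie in the boundary of that subset.
\end{proof}

\section{Gibbs states and avoidance}\label{sec.gibbs}
In this section we attach an invariant measure to a sequence of totally geodesic submanifolds, and show that it charges neither the cusps nor irrelevant submanifolds of finite volume.

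\begin{lemma}\label{finvol}
Let $\cN$ be the image of a totally geodesic subspace $Y$, and suppose that it has finite volume. Then $\cN$ is properly immersed, the limit set of $\Gamma_Y$ is $\partial_\infty Y$, and $\cN\subset\core(\cM)$. There are only countably many such $\cN$.
\end{lemma}
\begin{proof}
If the immersion were not proper, $\Gamma_Y\ba Y$ would contain infinitely many disjoint balls of definite volume lying over a compact set. The limit set is $\partial_\infty Y$ by Poincar\'e recurrence, so $Y\subset\hull(\Lambda)$. Thus $Y$ is the smallest totally geodesic subspace containing the axes of the hyperbolic elements of $\Gamma_Y$. By dimension, finitely many axes suffice, so $Y$ is determined by a finite subset of $\Gamma$.
\end{proof}

Fix $k\ge2$. A \emph{leaf} is a $k$-dimensional totally geodesic subspace of $\hull(\Lambda)$. A \emph{sheet} of dimension $k$ is either a leaf, or a totally geodesic subset of $\hull(\Lambda)$ isometric to a closed half-space in a $k$-dimensional space of constant negative curvature. We say that $\cN$ \emph{contains} a sheet if some lift of $\cN$ does.

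Let $\cF$ be the manifold of \emph{flags} $y=(z,v)$, where $z\in\Gr_k(T\cM)$ and $v\in z$ is a unit vector. The geodesic flow lifts to a flow $g_t$ on $\cF$ by parallel transport of $z$, and $\|Dg_t\|\lesssim e^{b|t|}$. We regard the horospheres of a sheet as subsets of $\cF$, and write $W_1(y)$ for the unit ball about $y$ in its horosphere. Let $\Sigma_\cN\subset\cF$ be the set of flags tangent to $\cN$.

\subsection*{Gibbs states}
A \emph{Gibbs state} is a $g_t$-invariant probability measure on the flags tangent to leaves, whose conditional measures on horospheres have densities $\varrho$ satisfying
$$\frac{\varrho(y')}{\varrho(y)}=\lim_{t\to\infty}\frac{\operatorname{Jac}g_{-t}(y')}{\operatorname{Jac}g_{-t}(y)}.$$
The Jacobians are taken along horospheres. These are the Gibbs $u$-states of Pesin and Sinai \cite{PS}; see \cite{BGM,Al} for laminations. The densities are positive. So if a set is conull, it contains almost every point of the horosphere of almost every flag.

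Let $W_i$ be unit discs in horospheres of leaves, with normalized volumes $\lambda_i$, and let $T_i\to\infty$. Put
\begin{equation}\label{avg}
m_i=\frac1{T_i}\int_0^{T_i}(g_t)_*\lambda_i\,dt .
\end{equation}
We also allow $W_i$ to be a fixed disc in a half-space, provided its forward geodesics end in the open boundary hemisphere. We use two standard facts from these references.
\begin{itemize}
\item Every weak limit of $m_i$ of total mass one is a Gibbs state.
\item Almost every ergodic component of a Gibbs state is a Gibbs state.
\end{itemize}
Their proofs are local and need no compactness. The first holds because, up to mass $o(1)$, the measure $m_i$ is a superposition of measures on plaques whose densities are ratios of Jacobians, and these ratios converge uniformly. The second holds because backward Birkhoff averages are constant on horospheres. The same bounded distortion and Fubini's theorem give, uniformly over Borel sets $B$,
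\begin{equation}\label{fubini}
m_i(B)\lesssim\int\vol\big(B\cap W_1(y)\big)\,dm_i(y)+o(1).
\end{equation}

\begin{lemma}\label{single}
If an ergodic Gibbs state gives positive mass to one leaf $L$, then $\Gamma_L\ba L$ has finite volume.
\end{lemma}
\begin{proof}
By ergodicity, the measure $m$ lives on $T^1(\Gamma_L\ba L)$. Take a continuous $\varphi\ge0$ of compact support on this space with $\int\varphi\,dm>0$. The forward averages of $\varphi$ converge to $\int\varphi\,dm$ at almost every point of some horosphere. Their limit depends only on the forward endpoint, so they converge to this value Liouville almost everywhere. By Fatou's lemma, $\vol\big(T^1(\Gamma_L\ba L)\big)\int\varphi\,dm\le\int\varphi\,d\vol<\infty$.
\end{proof}

\begin{lemma}\label{asym}
Let $m$ be an ergodic Gibbs state. Every conull set $\Omega$ contains distinct flags $y,y'$ having lifts to $X$ with $d(g_ty,g_ty')\to0$ as $t\to+\infty$.
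\end{lemma}
\begin{proof}
Let $\bar m$ be the image of $m$ in $T^1\cM$. By Otal and Peign\'e \cite{OP}, its entropy is computed by an increasing generating partition subordinate to the strong unstable foliation. So the entropy vanishes if and only if the unstable conditional measures are Dirac masses. The same holds for the stable ones, by reversing time. The unstable conditionals are not Dirac masses, because $\bar m$ vanishes on every Borel set that meets each strong unstable leaf in a countable set. Hence every $\bar m$-conull set contains distinct vectors $v,v'$ on one strong stable leaf.

Write $m=\int m_v\,d\bar m(v)$, with $m_v$ equivariant under the flow. Choose a compact set $Q$ with $\bar m(Q)>1/2$ on which $m_v$ depends continuously on $v$. We may take $v,v'$ Birkhoff generic for $Q$, with $m_v(\Omega)=m_{v'}(\Omega)=1$. The flow is isometric on fibers. Since $v$ and $v'$ approach each other exponentially, there is an isometry $h$ between their fibers with $d(g_ty,g_thy)\to0$. Both $g_tv$ and $g_tv'$ lie in $Q$ at arbitrarily large times, so $h_*m_v=m_{v'}$. Take $y'=hy$ for an $m_v$-typical $y$.
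\end{proof}

\subsection*{The avoidance theorem}
By geometric finiteness \cite{Bow}, there is a $\Gamma$-invariant family of disjoint horoballs whose complement in $\hull(\Lambda)$ is compact modulo $\Gamma$. Let $\hgt\ge0$ denote the depth in these horoballs. It is $1$-Lipschitz and proper on $\core(\cM)$.

\begin{theorem}\label{avoid}
Let $F_1,F_2,\dots$ be $k$-dimensional sheets, either all leaves or all equal. There is an ergodic Gibbs state $m$, lying over the closure of the union of their images, with the following property. If $\cN$ has finite volume and contains $F_i$ for only finitely many $i$, then $m(\Sigma_\cN)=0$.
\end{theorem}
\begin{proof}
Choose discs $W_i$ in $F_i$ as above. For $\cN$ as in the statement, with lift $Y$, work in the flag bundle of $\Gamma_Y\ba X$. Let $\rho$ be the distance to the flags tangent to $Y$, and put $\tilde\rho=\rho\,e^{b\hgt}$. For large $i$, the infimum $r_i$ of $\min(1,\tilde\rho)$ over all lifts of $W_i$ is positive, since a sheet tangent to $Y$ is contained in $Y$. As there are countably many $\cN$, we can choose $T_i$ so large that $\max_{W_i}\hgt=o(T_i)$ and $|\log r_i|=o(T_i)$ for each $\cN$. Pass to a subsequence along which the measures \eqref{avg} converge vaguely to a measure $m$.

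Fix $T$. If $\chi\le0$ is a function on $\cF$ which is $o(T_i)$ on $\bigcup_{0\le t\le T}g_tW_i$, then telescoping gives
\begin{equation}\label{tele}
\limsup_i\int(\chi\circ g_T-\chi)\,dm_i\le0 .
\end{equation}

\emph{Step 1: no mass escapes.} Suppose that $\alpha=1-m(\cF)>0$. Let $B_\theta$ be the set of flags of height more than $2$ whose vector makes an angle less than $\theta$ with the direction to the center of the horoball. The diameter of $B_\theta\cap W_1(y)$ tends to $0$ with $\theta$, uniformly in $y$. By \eqref{fubini}, we can fix $\theta$ with $\limsup m_i(B_\theta)<\alpha/8$. Outside $B_\theta$, a flag of height more than $T+2$ loses height at least $T-C_\theta$ in time $T$. Take $T=2C_\theta$, $H>2$ and $\chi=-\max(\hgt-H,0)$. Then $\chi\circ g_T-\chi$ is bounded by $T$, vanishes on $\{\hgt\le H-T\}$, and is at least $T/2$ on $\{\hgt>H+T\}\setminus B_\theta$. So \eqref{tele} gives
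$$0\ge \tfrac12T\alpha-\tfrac3{16}T\alpha-T\,m\{|\hgt-H|\le T\},$$
which fails for large $H$. Hence $m$ is a Gibbs state.

\emph{Step 2: $m(\Sigma_\cN)=0$.} The region $\{\tilde\rho\le1\}$ maps to $\cF$ with bounded multiplicity. Indeed, a flag $y$ leaves the horoballs, forward or backward, within time $\hgt(y)+O(1)$. All translates of $Y$ to which $y$ is $e^{-b\hgt(y)}$-close are then still at bounded distance, and the translates of $Y$ are locally finite. We lift $m_i$ and $m$ to the cover, and suppose that $\alpha=m\{\rho=0\}>0$.

Let $\eta>0$. By Step 1, choose $H$ with $m_i\{\hgt>H\}<\eta$ on $\cF$ for all large $i$. Put
$$B=\{y:\ \hgt(y)\le H,\ \rho(y)<\e,\ \rho(g_Ty)<e^{aT/2}\rho(y)\}.$$
We claim that, for $T$ large and then $\e$ small, $\vol(B\cap W)\le\eta$ for every unit horospherical disc $W$ which lies in a sheet not contained in $Y$, at distance at least $1/\e$ from the boundary of the sheet.

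Consider pairs $(W,\xi)$, where $W$ is a unit disc of height at most $H+2$ in a leaf $L\subset Y$, and $\xi$ is a Jacobi field along $L$, normal to $Y$, with unit $1$-jet at the center of $W$. These pairs form a compact family modulo $\Gamma_Y$. The unstable component of $\xi$ along the geodesic of $y\in W$ is continuous in $y$, and is nonzero almost everywhere by Lemma \ref{basic}(4). By compactness, it is bounded below, uniformly over the family, outside a set of volume $\eta/2$. Outside that set, $\|\xi\|$ grows by a factor $\gtrsim_{\eta,H} e^{aT}$ in time $T$. Now $\rho$ is comparable to the $1$-jet of the displacement of the sheet from $Y$. If the claim failed for a large fixed $T$ and $\e\to0$, the rescaled displacements would converge to a pair $(W,\xi)$ violating this growth. This proves the claim. By \eqref{fubini}, $\limsup m_i(B)\lesssim\eta$.

There is a constant $\kappa$ with $|\log\tilde\rho\circ g_T-\log\tilde\rho|\le\kappa T$ for $T\ge1$. Let $\chi=\min(0,\log(\tilde\rho/\e))$ and $\varphi=\chi\circ g_T-\chi$. Then $|\varphi|\le\kappa T$, and $\varphi=0$ where $\tilde\rho\ge\e e^{\kappa T}$. Take $T\ge4bH/a$. On $\{\tilde\rho<\e e^{-\kappa T}\}$ we have $\varphi\ge aT/4$, except on $B$ and where $\hgt$ or $\hgt\circ g_T$ exceeds $H$. Applying \eqref{tele} to the sum of $\chi$ over the fibers of the cover, we get
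$$0\ge\tfrac14aT\alpha-CT\eta-\kappa T\,m\{0<\tilde\rho\le\e e^{\kappa T}\},$$
with $C$ independent of $\eta$, $T$ and $\e$. This fails if $\eta$ is small and $\e\to0$.

Finally, replace $m$ by a typical ergodic component.
\end{proof}

\section{The tangent space to the support of a Gibbs state}\label{sec.tangent}
In Sections \ref{sec.tangent}--\ref{sec.drift} we fix
$$\text{an ergodic Gibbs state $m$ which gives zero mass to every leaf.}$$
Let $Z\subset\Gr_k(T\cM)$ be the image of $\supp m$. Since $\supp m$ is saturated by horospheres and by the flow, $Z$ is a closed union of leaves. Conull sets project to dense subsets of $Z$, and every point of $Z$ is a limit of points on other leaves. In this section we linearize $Z$.

\subsection*{The Zariski tangent space}
Let $z\in Z$ have base point $x$ and leaf $L$. The Levi-Civita connection gives
$$T_z\Gr_k(T\cM)=z\oplus\mathcal J_z,\qquad\mathcal J_z=z^\perp\oplus\Hom(z,z^\perp),$$
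and $\mathcal J_z$ is the space of $1$-jets of normal fields. A leaf $L'$ passing close to $z$ is locally the graph of a normal field. We write $D(z,L')\in\mathcal J_z$ for its $1$-jet at $x$.

Let $T_zZ$ be the common kernel of the differentials at $z$ of all smooth functions that vanish on $Z$ near $z$. It contains the leaf directions, so $T_zZ=z\oplus V_z$ with $V_z\subset\mathcal J_z$.

\begin{lemma}\label{zariski}
\begin{enumerate}
\item For each leaf $L$ of $Z$ there is a space $V=V(L)$ of Jacobi fields along $L$ whose $1$-jets at each tangent plane $z$ of $L$ form $V_z$.
\item There is an open conull union of leaves $Z^\circ\subset Z$ over which $V_z$ is locally the restriction of a smooth bundle. Locally uniformly in $z\in Z^\circ$, every leaf $L'$ of $Z$ satisfies
$$D(z,L')\in V_z+O(|D(z,L')|^2).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $z_s$ be a curve of planes with $z_0=z$ and derivative in $V_z$. The second fundamental form of $\exp(z')$, at a point depending smoothly on $z'$, is a smooth function of $z'$ vanishing on $Z$. So it is $O(s^2)$ along $z_s$, and the normal variation field $\xi$ of $\exp(z_s)$ is a Jacobi field along $L$. If $u$ is a local section of the tautological bundle, then $z'\mapsto T_{\exp u(z')}\exp(z')$ is smooth and maps $Z$ into $Z$. Its differential therefore preserves Zariski tangent spaces. This shows that the $1$-jet of $\xi$ at every other tangent plane $z''$ of $L$ lies in $V_{z''}$. The claim follows by symmetry.

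(2) The dimension of $T_zZ$ is upper semicontinuous and constant on leaves. Let $Z^\circ$ be the set where it is minimal; it is conull by ergodicity. Near $z\in Z^\circ$, choose functions vanishing on $Z$ whose differentials are independent and cut out $T_zZ$. Their zero set is a submanifold containing $Z$. By dimension, its tangent space is $T_{z'}Z$ at every nearby $z'\in Z$. Both assertions follow.
\end{proof}

For $\zeta\in\partial_\infty L$, let $V^{b}(\zeta)\subset V$ be the space of fields bounded at $\zeta$, and let $V^s(\zeta)\subset V^b(\zeta)$ be the space of those that decay at $\zeta$. Each is defined by a uniform inequality along rays, so these families of subspaces have closed graph over $Z^\circ$. We write $y^\pm$ for the endpoints of the geodesic of a flag $y$.

\begin{lemma}\label{split}
For almost every $y$ and \emph{every} $\zeta\ne y^-$ in the boundary of its leaf,
$$V=V^s(\zeta)\oplus\big(V^b(\zeta)\cap V^b(y^-)\big)\oplus V^s(y^-).$$
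The dimensions of the summands do not depend on $y$ or $\zeta$.
\end{lemma}
\begin{proof}
Apply Oseledets' theorem to $V$ with the norms $\|\cdot\|_x$. A field with negative exponent decays at $y^+$, and one with positive exponent decays at $y^-$. One with zero exponent vanishes along the geodesic, by \eqref{rauch}. With Lemma \ref{basic}(3), this gives the splitting for $\zeta=y^+$, with constant dimensions $s,d_0,d$.

For almost every $y$, the same then holds for a dense set of $\zeta$. By closedness, $\dim V^s(\zeta)\ge s$ and $\dim V^b(\zeta)\ge s+d_0$ for all $\zeta$. These two spaces meet $V^b(y^-)$ and $V^s(y^-)$, respectively, only in $0$. So both inequalities are equalities, and the splitting follows.
\end{proof}

We call a flag \emph{generic} if it lies over $Z^\circ$ and satisfies Lemma \ref{split}. We will shrink this conull set later. The splitting at $\zeta=y^+$ is continuous on generic flags, by closedness and constancy of dimensions.

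\subsection*{Nearby leaves}
The drift will need nearby leaves that diverge in the past.

\begin{prop}\label{pairs}
Let $Q_1\subset Q_2\subset\cdots$ be compact sets of generic flags with $m(Q_j)\to1$. Then there are $j$, flags $y_n\to y_*$ in $Q_j$, and leaves $L_n$ of $Z$, such that
\begin{itemize}
\item $D_n=D(y_n,L_n)$ is nonzero and tends to $0$;
\item $D_n/|D_n|$ tends to the $1$-jet of a field in $V\setminus V^b(y_*^-)$.
\end{itemize}
In particular, $s=\dim V^s(y^+)$ is positive.
\end{prop}
\begin{proof}
A \emph{secant} along a leaf $L$ of $Z$ is a nonzero limit of rescaled displacements of leaves of $Z$ converging to $L$. Secants exist and belong to $V(L)$. If some $y\in\bigcup Q_j$ has a secant that is unbounded at $y^-$, take $y_n=y$. So assume that all secants are bounded at $y^-$, for all such $y$.

Let $f(y)$ be the maximum of $|\xi(x)|/\|\xi\|_x$ over all secants, where $x$ is the base point of $y$. This is a Borel function. It is not zero almost everywhere, since a secant cannot vanish on a dense subset of its leaf. Let $\Omega$ be the conull set of $y\in\bigcup Q_j$ such that $\limsup_{t\to\infty}f(g_{-t}y)>0$ and such that the forward orbit returns to some $Q_j$ at arbitrarily large times. Choose asymptotic flags $y,y'\in\Omega$ by Lemma \ref{asym}, with leaves $L,L'$ in $X$. Let $c$ be the geodesic of $y$.

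Suppose that $L=L'$. Then $y^-\ne y'^-$, and every secant vanishes along the geodesic joining these two points. Since $c(-t)$ approaches that geodesic, $f(g_{-t}y)\to0$, which is a contradiction.

So $L\ne L'$, and $D(t)=D(g_ty,L')$ is nonzero and tends to $0$. The function $h(t)=d(c(t),L')$ is convex and tends to $0$, so it is non-increasing. We claim that $|D(t)|\lesssim h(t)$. The ray in $L'$ from the point nearest to $c(t)$ to $y^+$ bounds, with $c$, an ideal triangle of area $O(h(t))$. The tangent planes of $L$ and $L'$ are parallel along the two rays and agree in the limit. So at time $t$ they differ by at most the holonomy of this triangle, which proves the claim.

Choose $t_n\to\infty$ with $y_n=g_{t_n}y\to y_*$ in some $Q_j$ and $D(t_n)/|D(t_n)|\to\xi\in V$. Along the geodesic of $y_*$, the function $|\xi|$ is the limit of $h(t_n+\cdot)/|D(t_n)|$. It is therefore non-increasing, and positive at time $0$. So $\xi$ restricts to a nonzero stable field, which is unbounded at $y_*^-$.
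\end{proof}

\section{Rigidity of Jacobi fields}\label{sec.linear}
In this section we show that the leaves of $Z$ have constant curvature, and that the ambient curvature is constant in one more direction.

Fix a generic flag $y=(z,v)$ with base point $x$, leaf $L$ and geodesic $c$. Write the splitting of Lemma \ref{split} at $\zeta=y^+$ as
$$V=V^s\oplus V^0\oplus V^u .$$
Thus $V^0$ consists of the fields in $V$ that vanish along $c$. By Lemma \ref{basic}(3), a nonzero field in $V^s$ or $V^u$ has no zeros.

\subsection*{Boundary values}
Let $U=z\cap v^\perp$. For $w\in U$, let $c_w$ be the geodesic attached by Lemma \ref{lin} to the unstable field with value $w$ at $x$, and let $\zeta_w$ be its forward endpoint. For $\xi\in V$ there is a unique $\eta\in V^u$ such that $\xi-\eta$ is bounded at $\zeta_w$. We put
$$\beta_\xi(w)=\eta(x).$$
So $\beta_\xi$ is constant for $\xi\in V^u$, and $\beta_\xi(w)=0$ exactly when $\xi$ is bounded at $\zeta_w$.

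\begin{lemma}\label{boundary}
\begin{enumerate}
\item Let $\Psi\in V^0$, and let $J$ be an unstable field of $L$ along $c$. Then $\nabla_J\Psi$ is the restriction to $c$ of a field in $V^u$, and $\beta_\Psi(w)=\nabla_w\Psi$.
\item For $\xi\in V$, the map $\beta_\xi$ is differentiable. Its derivative at each point is $\nabla\Psi|_U$ for some $\Psi\in V^0$.
\item Let $\xi\in V^s$, let $J\ne0$ be a stable field of $L$ along $c$, and let $\zeta_w$ be the backward endpoint of $c_J$. Then there is $\Psi\in V^0$ with
$$\nabla_w\Psi=\beta_\xi(w)\qquad\text{and}\qquad\xi|_c=\nabla_J\Psi .$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $w=J(0)$, and choose $\eta\in V^u$ with $\Psi-\eta$ bounded at $\zeta_w$. This field is also bounded at $y^-$, so it vanishes along $c_w$. As $t\to-\infty$, the norm $\|\Psi\|_{c(t)}$ is constant, while $\|\eta\|_{c(t)}$ and $|J(t)|$ are $O(e^{at})$. Taylor's formula at $c(t)$ and Lemma \ref{lin} give $\nabla_J\Psi-\eta=O(e^{2at})$ along $c$. The left side is a Jacobi field, so it vanishes by \eqref{gap}.

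(2) Fix $w$. We have $V=V^s(\zeta_w)\oplus V^0\oplus V^u$. By (1), it suffices to prove that $\beta_\xi(w')=O(|w'-w|^{2a/b})$ for $\xi\in V^s(\zeta_w)$, since $2a/b>1$. Put $T=b^{-1}\log|w'-w|^{-1}$. By Lemma \ref{lin}, $d(c_w(T),c_{w'}(T))\lesssim1$, so $\|\xi\|_{c_{w'}(T)}\lesssim e^{-aT}$. Let $\eta\in V^u$ be the field defining $\beta_\xi(w')$. Along $c_{w'}$ it is the unstable component of $\xi$. Hence $|\eta(c_{w'}(T))|\lesssim e^{-aT}$, and $|\eta(c_{w'}(0))|\lesssim e^{-2aT}$ by \eqref{rauch}. Evaluation at $c_{w'}(0)$ is injective on $V^u$, uniformly for $w'$ near $w$, so the estimate follows.

(3) By (2), the derivative of $t\mapsto\beta_\xi(tw)$ lies in the fixed subspace $\{\nabla_w\Psi:\Psi\in V^0\}$. Since $\beta_\xi(0)=0$, there is $\Psi\in V^0$ with $\nabla_w\Psi=\beta_\xi(w)$. Then $\xi-\Psi$ is bounded at $\zeta_w$ and at $y^+$, so it vanishes along $c_J$. Taylor's formula gives $\xi-\nabla_J\Psi=O(e^{-2at})$ along $c$ as $t\to+\infty$. Now apply \eqref{gap}.
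\end{proof}

\subsection*{The leaves are hyperbolic}

\begin{prop}\label{const}
The leaf $L$ has constant curvature.
\end{prop}
\begin{proof}
By Proposition \ref{pairs} there is a nonzero $\xi\in V^s$. Put $\sigma=\xi(x)\neq0$. By Lemma \ref{boundary}(3), for every nonzero $p\in U$ there is $\Psi\in V^0$ with $\nabla_p\Psi=\sigma$. If $p$ is an eigenvector of $R(\cdot,v)v$, then by Lemma \ref{basic}(1), $\sigma$ is an eigenvector with the same eigenvalue. Hence $R(\cdot,v)v$ is scalar on $U$. It remains to prove that $G=\operatorname{Isom}(L)$ is transitive on $T^1L$.

Write $\xi|_c=\nabla_J\Psi$ with $J$ stable. Along $c$, the Killing field $\mathsf K(\Psi,\xi)$ tends to $0$ as $t\to+\infty$, and its inner product with $J$ is $|\xi|^2\ne0$. So it is a nonzero stable field, and it is unbounded as $t\to-\infty$. Therefore $G$ does not fix $y^-$.

By Lemma \ref{boundary}(1) there is $\eta\in V^u$ with $\eta(x)=\sigma$. Along $c$ we have
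$$|\mathsf K(\eta,\xi)|\lesssim\|\eta\|\,\|\xi\|\lesssim e^{(b-a)|t|}.$$
Since $b-a<a$, the part of this Jacobi field normal to $c$ vanishes. Its tangential part is $\langle\eta',\eta\rangle-\langle\xi,\xi'\rangle\ge2a|\sigma|^2$, evaluated at $t=0$. So $G$ contains a one-parameter group translating along $c$.

We have used only the splitting of Lemma \ref{split}, which holds for every $\zeta\ne y^-$. So every geodesic $c'$ of $L$ issuing from $y^-$ is translated by a one-parameter group $h_t\subset G$. Parametrize $c'$ to be backward asymptotic to $c$. Then $h_t\dot c(-t)\to\dot c'(0)$, and $\dot c(-t)\in Gv$. The orbit $Gv$ is closed, so it contains every vector with backward endpoint $y^-$. In particular, the stabilizer of $y^-$ is transitive on the remaining boundary points. As $G$ does not fix $y^-$, it is transitive on $\partial_\infty L$, and hence on $T^1L$.
\end{proof}

By ergodicity and continuity, all leaves of $Z$ have the same constant curvature. We rescale the metric so that it is $-1$. Then
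\begin{equation}\label{b2}
a\le1\le b<2 .
\end{equation}
Let
$$\cR(p,q)r=R(p,q)r+\langle q,r\rangle p-\langle p,r\rangle q$$
be the difference between $R$ and the tensor of constant curvature $-1$. It vanishes on every plane of $Z$.

\subsection*{A flat normal subbundle}
Put $E=\{\xi(x):\xi\in V^s\}$. This space has dimension $s>0$.

\begin{prop}\label{flat}
The space $E$ extends to a parallel subbundle of the normal bundle of $L$, and:
\begin{enumerate}
\item every $1$-jet of a section of $E$ is the $1$-jet of a field in $V$;
\item $\cR(\nu,p)q=\cR(p,q)\nu=0$ for $\nu\in E$ and $p,q\in TL$, so $E$ is flat;
\item if $\xi\in V$ vanishes at $x$, then $\nabla_v\xi\in E$, and $\cR(\nabla_w\xi,v)v=0$ for all $w\in U$.
\end{enumerate}
\end{prop}
\begin{proof}
Use the upper half-space model of $L$, with $y^-=\infty$ and $c(t)=(0,e^{-t})$. Then $c_w(t)=(w,e^{-t})$ and $\zeta_w=w$. Inversion in the unit sphere shows that, for stable $J$, the backward endpoint of $c_J$ is $w$ exactly when $J(0)=w/|w|^2$. So Lemma \ref{boundary}(3) gives
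$$\beta_\xi(w)=|w|^2\,\xi(x)\qquad(\xi\in V^s).$$
Let $\mathcal Q$ be the span of the functions $1,w_1,\dots,w_{k-1},|w|^2$. By the last formula and Lemma \ref{boundary}(1),(2), every map in $\mathcal Q\otimes E$ is of the form $\beta_\xi$. The map $\xi\mapsto\beta_\xi$ is injective, so we obtain a subspace $V_1\cong\mathcal Q\otimes E$ of $V$. It has dimension $(k+1)s$ and contains $V^s$. The constants in $\mathcal Q\otimes E$ correspond to fields in $V^u$.

Let $x'\in L$. The functions $q\in\mathcal Q$ whose zero spheres bound hemispheres through $x'$ span a space of dimension $k$. For such a $q$, some geodesic through $x'$ joins two zeros of $q$. So the field corresponding to $q\nu$ vanishes at $x'$, by Lemma \ref{basic}(3). Thus evaluation of $V_1$ at $x'$ has a kernel of dimension at least $ks$. It is injective on the constants, so its rank is exactly $s$. The values of $V_1$ therefore form a subbundle $E$ of rank $s$. Since fields are determined by their $1$-jets, counting dimensions gives (1), with the field in $V_1$.

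Write $\xi\in V_1$ as $\sum f_i\nu_i$ in a local frame of $E$, and suppose that $\xi(x')=0$. At $x'$ we have $0=\nabla^2_{u,u}\xi\equiv2\sum(uf_i)\nabla_u\nu_i$ modulo $E$. The numbers $uf_i$ are arbitrary by (1). Hence $E$ is parallel.

For (2), let $p,u\in T_{x'}L$ be orthonormal and let $\nu\in E$. Choose $\xi\in V_1$ with $\xi(x')=0$, $\nabla_u\xi=0$ and $\nabla_p\xi=\nu$. Taking $w=u$ in \eqref{ricci} gives $\cR(\nu,u)u=0$. Taking $w=p$ gives $R(u,\nu)p=R(p,u)\nu$. Polarizing the first identity yields $R(\nu,p)u=R(u,\nu)p$. The Bianchi identity now reads $3R(u,\nu)p=0$, and (2) follows.

For (3), write $\xi=\xi^s+\Psi+\eta$ according to the splitting. Then $\eta(x)=-\xi^s(x)\in E$, so $\eta\in V_1$ and $\xi\in V_1+V^0$. The derivatives of fields in $V_1$ lie in $E$. For $\Psi\in V^0$ we have $\nabla_v\Psi=0$, and $\cR(\nabla_w\Psi,v)v=0$ by Lemma \ref{basic}(1).
\end{proof}

\subsection*{Constant curvature in a normal direction}
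A unit normal vector $\nu$ to a leaf $L$ of $Z$ is \emph{hyperbolic} if it extends to a parallel field along $L$, and $\cR$ vanishes on $TL\oplus\br\nu$ at every point of $L$. This is a closed condition. For $z\in Z^\circ$, put
$$E_z=\{\nu\in z^\perp:\ \Hom(z,\br\nu)\subset V_z\}.$$

\begin{theorem}\label{linear}
For almost every $y=(z,v)$ we have $E_z=\{\xi(x):\xi\in V^s\}\ne0$. Moreover, $z$ has a neighborhood in $Z$ over which the spaces $E_{z'}$ are the restriction of a smooth bundle and all their unit vectors are hyperbolic.
\end{theorem}
\begin{proof}
For generic $y$, Proposition \ref{flat}(1),(3) gives $E_z=E$. The space $E_{z'}$ is the kernel of a smooth family of linear maps, and it has dimension $s$ on a dense set. By semicontinuity it has dimension $s$ at all $z'\in Z$ near $z$. There it is the restriction of a smooth bundle, and the identities of Proposition \ref{flat}(2) hold by continuity.

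The only component of $\cR$ on $z\oplus\br\nu$ not yet known to vanish is $\cR(\nu,p)\nu$, for $p\in z$. Let $w\in U$ be a unit vector. Near $z$ in $\Gr_k(T_x\cM)$, extend $v,w$ to orthonormal sections $u_1,u_2$ of the tautological bundle. Extend $\nu$ to a unit normal section which lies in $E_{z'}$ for $z'\in Z$. Consider the vector fields
$$\partial_i=\langle u_i,\cdot\rangle\,\nu\in\Hom(z',z'^\perp)\qquad(i=1,2)$$
on this Grassmannian. Make the same choices smoothly in the base point. At points of $Z$ these fields lie in the Zariski tangent space, so they preserve the ideal of functions vanishing on $Z$. So does their bracket. Hence $\Theta=[\partial_1,\partial_2](z)$ equals $\nabla\xi(x)$ for some $\xi\in V$ vanishing at $x$.

Regard all sections as functions with values in $T_x\cM$. For a section $p$ of the tautological bundle, $\partial_ip\equiv\langle u_i,p\rangle\nu$ modulo that bundle. Differentiating again gives
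$$\Theta p\equiv\langle u_2,p\rangle\,\partial_1\nu-\langle u_1,p\rangle\,\partial_2\nu\pmod{z\oplus\br\nu}.$$
So $\partial_1\nu\equiv\Theta w$ and $\partial_2\nu\equiv-\Theta v$. By Proposition \ref{flat}(2),(3), it follows that $\cR(\partial_i\nu,u_i)u_i=0$ at $z$ for $i=1,2$.

The function $\cR(\nu,u_i)u_i$ vanishes on $Z$, so its derivative along $\partial_i$ vanishes at $z$. By Proposition \ref{flat}(2), this derivative is $\cR(\partial_i\nu,u_i)u_i+\cR(\nu,u_i)\nu$. Hence $\cR(\nu,v)\nu=\cR(\nu,w)\nu=0$, and so $\cR$ vanishes on $z\oplus\br\nu$.

For almost every $y$, a dense set of points of $L$ are base points of generic flags. By continuity, $\cR(\nu,p)\nu=0$ along all of $L$, so every unit vector of $E_z$ is hyperbolic. The last assertion follows from density and closedness.
\end{proof}

From now on, generic flags are also required to satisfy Theorem \ref{linear}.

\section{Polynomial drift}\label{sec.drift}
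In this section we turn a hyperbolic normal vector into an actual totally geodesic half-space.

\begin{theorem}\label{key}
Let $m$ be an ergodic Gibbs state which gives zero mass to every leaf. Then every conull set contains a flag whose leaf bounds a half-space sheet of dimension $k+1$, lying over the image of $\supp m$ in $\cM$.
\end{theorem}

\subsection*{The frame bundle}
Let $\mathcal B$ be the bundle of orthonormal frames $p=(v,v_1,\dots,v_{k-1},\nu)$ of $X$. It has bounded geometry, and we write $p+\theta$ for the exponential of $\theta\in T_p\mathcal B$. The flow $g_t$ acts on $\mathcal B$ by parallel transport.

A vector $\theta\in T_p\mathcal B$ determines a Jacobi field $J_\theta$ along the geodesic of $p$. The variation of the frame is an integral of curvature against $J_\theta$. Hence $\|Dg_t\|\lesssim e^{b|t|}$. Also $|Dg_t\theta|\lesssim|\theta|$ for $t\ge0$ if $J_\theta$ is stable, and for $t\le0$ if $J_\theta$ is unstable.

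\begin{lemma}\label{prop}
Let $T\ge0$ and $\e e^T\lesssim1$. Suppose that $|Dg_t\theta|\lesssim\e e^t$ for $0\le t\le T$, and that $d(q,p+\theta)\lesssim\e^2$. Then
$$d(g_Tq,\ g_Tp+Dg_T\theta)\lesssim(\e e^T)^2 .$$
The same holds for negative times.
\end{lemma}
\begin{proof}
The step from time $j$ to time $j+1$ creates an error $O((\e e^j)^2)$. The remaining flow multiplies it by $O(e^{b(T-j)})$. Since $b<2$ by \eqref{b2}, the sum of these errors is $O((\e e^T)^2)$.
\end{proof}

Let $\sn^\pm$ be the vector field on $\mathcal B$ which moves the base point with velocity $\nu$, with covariant derivatives $v'=\pm\nu$, $\nu'=\mp v$ and $v_i'=0$. Define $\sn_i$ in the same way as $\sn^+$, with the roles of $\nu$ and $v_i$ exchanged. For $w\in\br^{k-1}$, let $u_w$ be the time-one map of $\sum w_i\sn_i$.

Let $\cS\subset\mathcal B$ be the closed set of frames whose first $k$ vectors span a plane of $Z$ and whose last vector is hyperbolic. It is invariant under $g_t$ and $u_w$. On $\cS$, the maps $u_w$ form an action of $\br^{k-1}$ by translation along horospheres.

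The brackets of our vector fields differ from those on the frame bundle of $\mathbb H^{k+1}$ only by terms involving $\cR$, and these vanish on $\cS$. So along orbits in $\cS$ the derivatives of $g_t$ and $u_w$ act on these fields as they do in $\mathbb H^{k+1}$. Thus, on $\cS$,
\begin{equation}\label{model}
g_tu_w=u_{e^tw}\,g_t,\qquad Dg_t\,\sn^\pm=e^{\pm t}\sn^\pm,\qquad J_{Du_w\sn^-}(t)=(e^{-t}+|w|^2e^t)\,\nu .
\end{equation}

\subsection*{Transverse translations}
For $p\in\cS$ and $\tau\in\br$, define
$$p*\tau=\lim_{t\to\infty}g_t\big(g_{-t}p+\tau e^{-t}\sn^+\big).$$
By Lemma \ref{prop} and $b<2$, the limit exists and is continuous in $(p,\tau)$. It satisfies $d(p*\tau,p+\tau\sn^+)\lesssim\tau^2$ for $|\tau|\le1$, and $g_t(p*\tau)=(g_tp)*(e^t\tau)$. Moreover, $q=p*\tau$ is the only frame with
\begin{equation}\label{star}
d\big(g_{-t}q,\ g_{-t}p+\tau e^{-t}\sn^+\big)=O(e^{-2t})\quad\text{as }t\to\infty,
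\end{equation}
since $\|Dg_t\|\lesssim e^{bt}$.

\begin{lemma}\label{half}
Let $p\in\cS$.
\begin{enumerate}
\item If $p*\tau\in\cS$, then $(u_wp)*\tau=u_w(p*\tau)$ and $(p*\tau)*\tau'=p*(\tau+\tau')$.
\item If $p*\tau\in\cS$ for all $\tau\ge0$, then the leaf of $p$ bounds a half-space sheet of dimension $k+1$ which is a union of leaves of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply $g_{-t}$ to both sides and use \eqref{model}. All displacements become $O(e^{-t})$, and displacements of this size along smooth vector fields commute and add up to an error $O(e^{-2t})$. So both identities follow from \eqref{star}.

(2) By (1), $\tau\mapsto p*\tau$ is an integral curve of $\sn^+$. Consider
$$\Xi(t,w,\tau)=g_tu_w(p*\tau)=(g_tu_wp)*(e^t\tau)\in\cS\qquad(\tau\ge0).$$
Its partial derivatives are the geodesic field, $e^t\sn_i$ and $e^t\sn^+$. These project to $v$, $e^tv_i$ and $e^t\nu$. So the projection of $\Xi$ to $X$ is an immersion with induced metric $dt^2+e^{2t}(|dw|^2+d\tau^2)$, which is that of a hyperbolic half-space. Its tangent space is the span of the frame $\Xi$, and this span is parallel along each of these vector fields. Hence the immersion is totally geodesic. It is injective, because the half-space is convex and $X$ has no geodesic loops.
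\end{proof}

\begin{lemma}\label{drift}
Let $p_n,q_n\in\cS$ and $\delta_n\to0^+$. Suppose that
$$d(q_n,\ p_n+\delta_n\sn^-+\theta_n)\lesssim\delta_n^2,$$
where $|\theta_n|\lesssim\delta_n$ and $J_{\theta_n}$ is unstable. If $\delta_n|w_n|^2\to\tau>0$ and $u_{w_n}p_n\to p$ modulo $\Gamma$, then $p*\tau\in\cS$.
\end{lemma}
\begin{proof}
We drop the index $n$. Put $e^T=|w|$, $\hat w=w/|w|$ and $\e=\delta e^T$. Then $\e^2\asymp\delta$ and $\e e^T\to\tau$. On $\cS$ we have $u_w=g_Tu_{\hat w}g_{-T}$, and we follow the pair through these three maps.

Since $Dg_{-T}\theta=O(\delta)$, Lemma \ref{prop} gives
$$d(g_{-T}q_n,\ g_{-T}p_n+\e\,\sn^-)\lesssim\e^2 .$$
Next apply $u_{\hat w}$. By \eqref{model}, $Du_{\hat w}\sn^-=\sn^++\theta'$, where $\theta'$ is bounded and $J_{\theta'}$ is stable. Finally, fix $t\ge0$ and apply $g_{T-t}$. Lemma \ref{prop} gives
$$d\big(g_{-t}u_wq_n,\ g_{-t}u_wp_n+\e e^{T-t}\sn^+\big)\lesssim\e+e^{-2t},$$
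with a constant independent of $n$ and $t$. So any limit $q\in\cS$ of the frames $u_{w_n}q_n$ satisfies \eqref{star}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Consider the orthonormal frames
$$\hat p=(v,v_1,\dots,v_{k-1},\nu_1,\dots,\nu_s)$$
over $\cM$ whose first $k$ vectors span a plane $z\in Z$. Let $\hat m$ be the lift of $m$ for which $(v_i)$ and $(\nu_i)$ are uniformly distributed bases of $z\cap v^\perp$ and $E_z$. The maps $u_w$ act on these frames, moving the $\nu_i$ by parallel transport. The leaves have constant curvature, so the conditional measures of $m$ on horospheres are Euclidean volumes. As $E$ is parallel, $\hat m$ is invariant under $u_w$.

For a unit vector $\alpha\in\br^s$, put $p_\alpha=(v,v_1,\dots,v_{k-1},\sum\alpha_i\nu_i)$, and let
$$S(\hat p)=\{(\tau,\alpha):\ \tau\ge0,\ p_\alpha\in\cS,\ p_\alpha*\tau\in\cS\}.$$
This defines a map with closed graph, hence a Borel map, into the compact space of closed subsets of $[0,\infty)\times\mathbb S^{s-1}$. By Lemma \ref{half}(1), $S(u_w\hat p)=S(\hat p)$.

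By Lusin's theorem, choose compact sets $A_i$ with $\hat m(A_i)>1-8^{-i}$ on which $S$ is continuous. Let $G_j$ be the set of $\hat p$ such that, for all $i\ge j$, we have $\hat p\in A_i$ and
\begin{equation}\label{max}
\vol\{|w|\le r:\ u_w\hat p\notin A_i\}\le2^{-i}\vol\{|w|\le r\}\quad\text{for all }r>0 .
\end{equation}
By the maximal ergodic inequality for $\br^{k-1}$, $\hat m(G_j)\to1$. Choose increasing compact sets $\hat Q_j\subset G_j$ with $\hat m(\hat Q_j)\to1$, lying over generic flags in the given conull set.

Apply Proposition \ref{pairs} to the projections of the $\hat Q_j$. After passing to a subsequence, we obtain frames $\hat p_n\to\hat p_*$ in one $\hat Q_j$, over flags $y_n\to y_*$, and leaves $L_n$ with displacements $D_n$. By Lemma \ref{zariski}, $D_n$ is within $O(|D_n|^2)$ of the $1$-jet of some $\xi_n\in V$. Write $\xi_n=\xi_n^s+\xi_n'$, where $\xi_n^s$ decays at $y_n^+$ and $\xi_n'$ is bounded at $y_n^-$. The value of $\xi_n^s$ at the base point is $\delta_n$ times a unit vector of $E$, with coordinates $\alpha_n$. We have $\delta_n\asymp|D_n|$, by Proposition \ref{pairs} and the continuity of the splitting. We may assume that $\alpha_n\to\alpha$. Put $p_n=(\hat p_n)_{\alpha_n}\in\cS$.

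Let $q_n$ be a frame at distance $O(\delta_n)$ from $p_n$ whose first $k$ vectors are tangent to $L_n$ and whose last vector lies in $E$. It exists and belongs to $\cS$, by Theorem \ref{linear} at $y_*$. We take its base point and first vector to be those lying over the base point and first vector of $p_n$ in the graph $L_n$. The displacement from $p_n$ to $q_n$ then has the same Jacobi field as $\xi_n$, up to $O(\delta_n^2)$ in the initial data. Along the geodesic of $y_n$, the field $\xi_n^s$ is $\delta_ne^{-t}\nu$ and the field $\xi_n'$ is unstable. So $p_n$ and $q_n$ satisfy the hypothesis of Lemma \ref{drift}.

Let $0<\tau_1<\tau_2$, and choose $i\ge j$ with $2^{-i}<1-(\tau_1/\tau_2)^{(k-1)/2}$. By \eqref{max} there are $w_n$ with $\delta_n|w_n|^2\in[\tau_1,\tau_2]$ and $u_{w_n}\hat p_n\in A_i$. Along a subsequence, $\delta_n|w_n|^2\to\tau$ and $u_{w_n}\hat p_n\to\hat p_\infty\in A_i$. By Lemma \ref{drift}, $(\tau,\alpha)\in S(\hat p_\infty)$. By continuity on $A_i$ and invariance,
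$$S(\hat p_\infty)=\lim S(u_{w_n}\hat p_n)=\lim S(\hat p_n)=S(\hat p_*).$$
The interval $[\tau_1,\tau_2]$ was arbitrary and $S(\hat p_*)$ is closed. So $S(\hat p_*)$ contains $[0,\infty)\times\{\alpha\}$, and Lemma \ref{half}(2) applies to $(\hat p_*)_\alpha$.
\end{proof}

\section{Closures and finiteness}\label{sec.proofs}
In this section we combine Theorems \ref{avoid} and \ref{key} to prove the results of the introduction. By Baire's theorem, one totally geodesic submanifold is a subset of another exactly when this holds for suitable lifts.

\subsection*{Rigidity}
The induction requires a statement about all sheets.

\begin{prop}\label{sheets}
Let $F$ be a sheet. The closure of its image in $\cM$ is a totally geodesic submanifold $\cN$ of finite volume which contains $F$. If $\dim\cN>\dim F$, or if $F$ has constant curvature, then $\cN$ has constant curvature.
\end{prop}
\begin{proof}
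We use downward induction on $k=\dim F$. Suppose first that $F$ lies in a leaf $Y$ of dimension $k$ and of finite volume. Every $\Gamma_Y$-orbit in $Y$ accumulates on all of $\partial_\infty Y$, so it meets $F$. Hence $F$ and $Y$ have the same image, and the claims follow.

Otherwise, apply Theorem \ref{avoid} to the constant sequence $F$. The resulting measure $m$ gives zero mass to every leaf of finite volume, and hence to every leaf, by Lemma \ref{single}. In particular $k<\dim\cM$. By Theorem \ref{key}, there is a flag $y$ with two properties:
\begin{itemize}
\item $y\notin\Sigma_\cN$ for each of the countably many $\cN$ of finite volume that do not contain $F$;
\item the leaf of $y$ bounds a half-space sheet $F'$ of dimension $k+1$, lying over the closure of the image of $F$.
\end{itemize}
By induction, the closure of the image of $F'$ is a totally geodesic submanifold $\cN$ of finite volume and constant curvature. Since $y\in\Sigma_\cN$, it contains $F$. It is closed and lies in the closure of the image of $F$, so it equals that closure.
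\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Apply Proposition \ref{sheets} to a lift of $\cN$. If $\overline\cN\ne\cN$, then $\dim\overline\cN>\dim\cN$.
\end{proof}

\subsection*{Finiteness}

\begin{prop}\label{infinite}
Let $\cN_1,\cN_2,\dots$ be distinct totally geodesic submanifolds of finite volume. Then infinitely many of them are properly contained in a single totally geodesic submanifold of finite volume and constant curvature.
\end{prop}
\begin{proof}
We may assume that they all have dimension $k$. Apply Theorem \ref{avoid} to their lifts. A $k$-dimensional submanifold contains at most one $\cN_i$. So, by Lemma \ref{single}, $m$ gives zero mass to every leaf. By Theorem \ref{key}, there is a flag $y$ whose leaf bounds a half-space sheet of dimension $k+1$, and which lies in no $\Sigma_\cN$ for which $\cN$ has finite volume and contains only finitely many $\cN_i$. By Proposition \ref{sheets}, this sheet lies in some $\cN$ of finite volume and constant curvature. As $y\in\Sigma_\cN$, this $\cN$ contains infinitely many $\cN_i$, and $\dim\cN>k$.
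\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Consider the totally geodesic submanifolds of finite volume that are not properly contained in one of finite volume and constant curvature. By Proposition \ref{infinite} there are finitely many, say $\cN_1,\dots,\cN_r$. Every other totally geodesic submanifold of the core is properly contained in one of finite volume and constant curvature. This holds by definition if it has finite volume, and by Proposition \ref{sheets} otherwise. A containing submanifold of this kind with the largest dimension is one of the $\cN_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{proper}]
By hypothesis, no $\cN_j$ of constant curvature equals $\cM$. So every maximal totally geodesic submanifold of the core is one of the $\cN_j$.
\end{proof}

\subsection*{Arithmeticity}

\begin{proof}[Proof of Theorem \ref{arith}]
By Proposition \ref{infinite}, some of the given submanifolds are properly contained in a totally geodesic submanifold $\cN$ of finite volume and constant curvature. By maximality, $\cN=\cM$. So, up to scaling, $\cM$ is a real hyperbolic manifold of finite volume. It is arithmetic by \cite[Theorem 1.1]{BFMS}, stated in the introduction.
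\end{proof}

\end{document}
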